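\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\let\set\mathbb
\def\Tr{\operatorname{Tr}}
\def\Frac{\operatorname{Frac}}
\def\Gal{\operatorname{Gal}}
\def\sx{\mathsf{x}}
\def\sy{\mathsf{y}}
\def\cS{\mathcal{S}}
\def\cM{\mathcal{M}}

\begin{document}

\title[Algebraic quadrant walks with large steps]{A finite orbit and
decoupling characterize algebraic quadrant walks with small backward steps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 05A15; Secondary 14H05, 30F30, 60G50}
\keywords{Lattice walks, Gessel walks, large steps, algebraic functions,
D-finite functions, orbit, decoupling.}

\begin{abstract}
Gessel walks are a famous example of quarter plane walks with an algebraic
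complete generating function. We characterize this property for all
nondegenerate models whose steps are small in the backward directions or small
in the forward directions, with arbitrary positive weights and an arbitrary
starting point. The generating function is D-finite if and only if the orbit of
the model is finite. It is algebraic if and only if, in addition, the backward
steps are small and the starting monomial decouples. We also show that a finite
orbit no longer implies D-finiteness when large steps of both kinds are allowed.
\end{abstract}

\maketitle

\section{Introduction}

Fix a finite set of steps, and count by length and endpoint the lattice walks
that can be built from them. What kind of generating function results? It is
rational if the walks may use the whole plane, and algebraic if they are confined
to a half-plane. In the quarter plane, the answer depends on the steps in a
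delicate way. In this article, a \emph{model} consists of
\begin{itemize}
\item a finite step set $\cS\subset\set Z^2$,
\item a real weight $d_{ij}>0$ for every $(i,j)\in\cS$, and
\item a starting point $(a,b)\in\set N^2$.
\end{itemize}
The weight of a walk is the product of the weights of its steps. Let $q(n;i,j)$ be
the total weight of the walks of length $n$ from $(a,b)$ to $(i,j)$ that stay in
$\set N^2$, and put
\[
 Q(t;x,y)=\sum_{n,i,j\ge0}q(n;i,j)x^iy^jt^n,\qquad
 S(x,y)=\sum_{(i,j)\in\cS}d_{ij}x^iy^j .
\]
We write $\bar x=1/x$, and likewise for other variables. The series $Q$ is
\emph{D-finite} in a variable if it satisfies a nontrivial linear differential
equation in that variable with coefficients in $\set C[t,x,y]$. We simply call it
D-finite if this holds for each of the three variables.

A model has \emph{small backward steps} if $i,j\ge-1$ for all $(i,j)\in\cS$,
\emph{small forward steps} if $i,j\le1$ for all $(i,j)\in\cS$, and \emph{small
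steps} if it has both. It is \emph{nondegenerate} if the origin is interior to the
convex hull of $\cS$ and the walks reach points arbitrarily far from both axes.
The second condition follows from the first whenever $\cS$ contains a nonzero
element of~$\set N^2$.

The classification of models with small steps was begun by Bousquet-M\'elou and
Mishna~\cite{BMM}. Its most unexpected case is due to Bostan and Kauers.

\begin{thm}\label{thm:gessel}\cite{BK}
For the unweighted steps $\{\leftarrow,\swarrow,\nearrow,\rightarrow\}$ and the
starting point $(0,0)$, the series $Q(t;x,y)$ is algebraic.
\end{thm}

Their proof relied on large computations. Proofs by hand were found
later~\cite{BKR,BM,BBMR}, and the theorem is now explained by two notions that
make sense for any step set. Regard $k=\set C(t)$ as a subfield of
$L=\set C(x,y)$ by setting $t=1/S(x,y)$. The \emph{orbit}~\cite{BBM} is the set of
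pairs over $\overline L$ that can be reached from $(x,y)$ by changing one
coordinate at a time without changing the value of~$S$. It is finite if and only
if there is an \emph{invariant}, that is, an element of $k(x)\cap k(y)$ which is
transcendental over~$k$ \cite[Thm.~4.3]{BH}. An element of $L$ \emph{decouples} if
it belongs to $k(x)+k(y)$.

For small steps, $Q$ is D-finite exactly when the orbit is finite, and decoupling
accounts for the algebraic cases \cite{BMM,KR,BRS,BBMR}. Dreyfus, Elvey Price and
Raschel~\cite{DEPR} proved criteria of this kind for weighted small steps, in all
three variables. These results rest on the genus of the curve $tS=1$ being at most
one, and much less is known for large steps. Bostan, Bousquet-M\'elou and
Melczer~\cite{BBM} studied the 13\,110 models with steps in $\{-2,-1,0,1\}^2$ that
have a large step. They confirmed the link between the orbit and D-finiteness for
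all but 25 of them. Bonnet and Hardouin~\cite{BH,BH2} developed a Galois theory of
the orbit, which yields a test for decoupling when the orbit is finite. With it
they proved the algebraicity of several models with small backward steps, by a
strategy that has to be completed case by case. We are going to show:

\begin{thm}\label{thm:main}
Consider a nondegenerate model with small backward steps or with small forward
steps.
\begin{enumerate}
\item[(a)] If the orbit is finite, then $Q(t;x,y)$ is D-finite. If the orbit is
infinite, then $Q(t;x,y)$ is not D-finite in any of its variables.
\item[(b)] $Q(t;x,y)$ is algebraic if and only if the backward steps are small,
the orbit is finite, and $x^{a+1}y^{b+1}$ decouples.
\end{enumerate}
\end{thm}

There is no bound on the length of the steps or on the genus. The theorem places
Theorem~\ref{thm:gessel} in an infinite family of algebraic models predicted by
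Bonnet and Hardouin (Corollary~\ref{cor:H}), and it settles the 25 cases left
open in~\cite{BBM} (Corollary~\ref{cor:BBM}). One would like to have part~(a) for
all step sets. That statement is false.

\begin{thm}\label{thm:counter}
The unweighted model with steps $(2,0)$, $(1,1)$, $(0,2)$, $(-2,-1)$, $(-1,-2)$
and starting point $(0,0)$ has a finite orbit, but $Q(t;x,y)$ is not D-finite.
\end{thm}

For models with large steps of both kinds, we do not know whether D-finiteness
still forces a finite orbit, and we have no criterion for algebraicity.

The positive half of Theorem~\ref{thm:main} is proved by gluing an $x$-disk to a
$y$-disk along the curve $tS=1$. This is a formal power series version of a
construction from the theory of boundary value problems \cite{CB,FIM,HRT}, and our
use of invariants and decoupling follows~\cite{BBMR}. The negative half rests on
the fact that the part of the curve above the unit disk is connected, so that
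equations for the unknown series descend to identities between rational functions.
No computer calculation is needed. We use the closure properties of D-finite
series \cite{Li1,Li2} freely.

\section{Walks with small backward steps}\label{sec:back}

For any model, appending a step to a walk gives the functional equation
\begin{equation}\label{eq:K}\tag{K}
 KQ=F-A-B,
\end{equation}
where
\[
 K=xy(1-tS),\quad F=x^{a+1}y^{b+1},\quad A=txy\,[y^{<0}](SQ),\quad
 B=txy\,[x^{<0}y^{\ge0}](SQ).
\]
The brackets select the terms with the indicated exponents. Up to the factor $xy$,
the series $A+B$ counts walks stopped at their first exit from $\set N^2$. Note
that $A$ is a polynomial in $\bar y$ and $B$ is a polynomial in~$\bar x$.

In this section, unless we say otherwise, the backward steps are small. Then $K$ is
a polynomial, $A=A(x)\in\set R[x][[t]]$ and $B=B(y)\in\set R[y][[t]]$. The origin
is always assumed to be interior to the convex hull of~$\cS$. The other half of
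nondegeneracy enters only through Lemma~\ref{lem:irr}.

Let $M$ be the largest ordinate of a step, so that $\deg_yK=M+1$. By the Newton
polygon, $K(x,\cdot)$ has $M$ roots of valuation $-1/M$ in $t$, which are conjugate
over $\set C(x)((t))$, and one root $Y$ of positive valuation. The equation
$Y=tYS(x,Y)$ shows that $Y\in\set R_{\ge0}[x,\bar x][[t]]$ counts walks in $\set Z^2$
from the origin to their first visit at height~$-1$. Some steps add up to a vector
$(i,0)$ with $i>0$, and some to one with $i<0$. Repeating them, with the up steps
first, we see that
\begin{equation}\label{eq:unb}
 \text{the exponents of $x$ in $Y$ are unbounded above and below.}
\end{equation}

\begin{lem}\label{lem:nf}
Put $s=\sqrt t$. There are algebraic series $x_*,y_*\in t\set C[[t]]$ and
$0\ne\rho\in s\set C[[s]]$ such that, in the coordinates given by $x=x_*+\rho u$ and
$y=y_*+\rho v$,
\[
 K=\rho^2\bigl(uv-1-tR(u,v)\bigr),\qquad R(u,v)=\rho^{-2}E(\rho u,\rho v).
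\]
Here $E$ is a polynomial without terms of degree less than two, whose coefficients
are algebraic power series in~$t$.
\end{lem}
\begin{proof}
Since $K=xy+O(t)$, the implicit function theorem gives a critical point $(x_*,y_*)$
of $K$ in $(t\set C[[t]])^2$. Taylor's formula reads
$K(x_*+\xi,y_*+\eta)=-\varepsilon+\xi\eta-tE(\xi,\eta)$ with
$\varepsilon\in t\set C[[t]]$. The equation $\zeta=t\xi^{-2}E(\xi,\xi\zeta)$ has a
solution $\zeta\in t\set C[\xi][[t]]$. If $\varepsilon$ were zero, we would get
$Y=y_*+\xi\zeta\in\set C[x][[t]]$, contrary to~\eqref{eq:unb}. Take
$\rho=\sqrt\varepsilon$.
\end{proof}

The proof of Theorem~\ref{thm:main}, for both kinds of models, consists of four
steps.
\begin{enumerate}
\item[(I)] A finite orbit implies that $Q$ is D-finite.
\item[(II)] Small backward steps, a finite orbit and the decoupling of $F$ imply that
$Q$ is algebraic.
\item[(III)] If $Q$ is D-finite in one variable, then the orbit is finite.
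\item[(IV)] If $Q$ is algebraic, then the backward steps are small and $F$ decouples.
\end{enumerate}
We carry out (I) and (II) in \S\ref{sec:par}. In \S\ref{sec:desc} we prove (III) when
there is a large forward step, and (IV) when the backward steps are small. The
remaining cases are treated in Section~\ref{sec:fwd}.

\subsection{Parameterizing}\label{sec:par}

Let $w$ be a new variable. The equation
\[
 p+q=\log\bigl(1+tR(we^p,\bar we^q)\bigr)
\]
determines, order by order in $s$, two series $p\in sw\set C[w][[s]]$ and
$q\in s\set C[\bar w][[s]]$. By induction, the exponents of $w$ in their coefficients
of $s^n$ are $O(n)$. By Lemma~\ref{lem:nf}, the series
\[
 \sx=x_*+\rho we^p\in\set C[w][[s]],\qquad
 \sy=y_*+\rho\bar we^q\in\set C[\bar w][[s]]
\]
satisfy $K(\sx,\sy)=0$. The polynomial $K$ is irreducible over $k$, being linear in
$t$ with coprime coefficients. So every identity between elements of $k(x)$, $k(y)$
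and $k[x,y]$ that holds in $L$ also holds at $(\sx,\sy)$.

Let $\hat k=\set C((s))$, and let $\set K\supset\overline k$ be its algebraic closure,
with the $s$-adic absolute value. The rings $T_\pm=\set C[w^{\pm1}][[s]][1/s]$ consist
of the power series in $w^{\pm1}$ over $\hat k$ that converge for $|w^{\pm1}|\le1$. By
Weierstrass preparation, each nonzero element is a unit times a polynomial in
$w^{\pm1}$. The same fact shows that the substitutions $x\mapsto\sx$ and $y\mapsto\sy$
are injective on $\set C[x][[s]]$ and $\set C[y][[s]]$. Inside $\set C(w)((s))$ we have
\begin{equation}\label{eq:liou}
 \Frac T_+\cap\Frac T_-=\hat k(w),
\end{equation}
because an element of the intersection, multiplied by a suitable polynomial, has its
exponents of $w$ bounded on both sides.

\begin{lem}\label{lem:rigid}
If the orbit is finite, then $\sx$ and $\sy$ are algebraic over $\set C(w,s)$.
\end{lem}
\begin{proof}
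Let $I(x)=J(y)$ be an invariant. By~\eqref{eq:liou}, $\phi=I(\sx)=J(\sy)$ is a
nonconstant element of $\hat k(w)$. It suffices to show that $\phi\in\overline k(w)$.
This is an instance of the rigidity of branched covers.

The derivative $d\sx/dw=\rho(1+O(s))$ has no zero in $|w|\le1$, and $d\sy/d\bar w$ has
none in $|w|\ge1$. These two disks cover $\set P^1(\set K)$. Hence every critical value
of $\phi$ is a critical value of $I$ or of $J$, and lies in $\set P^1(\overline k)$. So
do $\phi(0)=I(x_*)$ and $\phi(\infty)=J(y_*)$.

Let $\delta$ be a derivation of $\set K$ over $\overline k$, extended by $\delta w=0$,
and put $\nu=\delta\phi/\phi'\in\set K(w)$. This function does not change if we invert
$\phi$ or add an element of $\overline k$ to it. So $\nu$ is regular at each finite
point where $\phi$ is unramified. At a finite ramification point $w_0$ we may assume
$\phi=(w-w_0)^e\phi_1$ with $e\ge2$ and $\phi_1(w_0)\ne0,\infty$, and again $\nu$ is
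regular. At infinity we may assume $\phi=cw^{-e}+\cdots$ with $e\ge1$ and $c\neq0$,
which gives $\nu=O(w)$. At zero we may assume $\phi=cw^e+\cdots$ with $e\ge1$ and
$c\ne0$. Here $c\in\overline k$, because $\sx=x_*+\rho w+O(w^2)$, and this gives
$\nu=O(w^2)$. Thus $\nu$ is a polynomial of degree at most one with a double zero, and
$\delta\phi=0$. As $\delta$ was arbitrary, $\phi\in\overline k(w)$.
\end{proof}

\begin{proof}[Proof of {\rm(I)}]
Multiply~\eqref{eq:K} by $z_1^az_2^b$ and sum over all starting points. This gives
$K\mathbf Q=\mathbf F-\mathbf A(x)-\mathbf B(y)$ with
$\mathbf F=xy/((1-z_1x)(1-z_2y))$. Substituting $(\sx,\sy)$, we get
\[
 \mathbf A(\sx)-\mathbf A(x_*)=[w^{>0}]\,\mathbf F(\sx,\sy),\qquad
 \mathbf B(\sy)+\mathbf A(x_*)=[w^{\le0}]\,\mathbf F(\sx,\sy).
\]
After the substitution $s\to sw^m$ with $m$ large, $\mathbf F(\sx,\sy)$ is an algebraic
power series, and each extraction is a Hadamard product with a rational series. So both
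right-hand sides are D-finite in $w,s,z_1,z_2$ \cite{Li1}. The field
$\set C(\sx,w,s,z_1,z_2)$ is closed under differentiation and finite over
$\set C(\sx,s,z_1,z_2)$. By the chain rule, $\mathbf A(x)-\mathbf A(x_*)$ is therefore
D-finite in $x,s,z_1,z_2$. The same argument applies to $\mathbf B(y)+\mathbf A(x_*)$.
Hence $\mathbf Q$ is D-finite in $t,x,y,z_1,z_2$.

Now $Q=[z_1^az_2^b]\mathbf Q$ is D-finite. So is $[x^ay^b]\mathbf Q$, which is the
generating function of the reversed model, with steps $-\cS$, started at $(a,b)$.
Reversal preserves the finiteness of the orbit, so this proves (I) for small forward
steps as well.
\end{proof}

\begin{proof}[Proof of {\rm(II)}]
Write $F=f(x)+g(y)$ in $L$. By \eqref{eq:K} and~\eqref{eq:liou},
\[
 W=A(\sx)-f(\sx)=g(\sy)-B(\sy)\in\hat k(w).
\]
Let $w_0$ be a pole of $W$ with $|w_0|\le1$. Then $\sx(w_0)$ is a pole of $f$, so
$\phi(w_0)\in\set P^1(\overline k)$ and $w_0\in\overline k$. The Laurent expansion of
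$f(\sx)$ at $w_0$ is algebraic over $\overline k(w)$, so its coefficients lie in
$\overline k$ by Puiseux's theorem. Hence the principal part of $W$ at $w_0$ is defined
over $\overline k$. Using $g(\sy)$, the same holds for $|w_0|\ge1$, including
$w_0=\infty$. If $c\in\hat k$ is the value of $W$ at a complex number that is not a
pole, it follows that $W-c\in\overline k(w)$. So $A(x)-c$ and $B(y)+c$ are algebraic
over $\set C(x,y,s)$, and by~\eqref{eq:K} so is~$Q$.
\end{proof}

\subsection{Specializing}\label{sec:spec}

For the converse statements we give $t$ a numerical value. We call this value
\emph{generic} if it is positive, sufficiently small, and outside a suitable countable
set. We continue to write $k$ and $L$ for the fields of the introduction.

Let $C$ be the compact Riemann surface of the curve $K=0$. The finite branch points of
the two projections $x,y\colon C\to\set P^1$ are finitely many Puiseux series in~$t$.
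Replacing $S(x,y)$ by $S(rx,r'y)$ with $r,r'>0$ affects none of the properties in
Theorem~\ref{thm:main}. We may thus assume that no branch point tends to a point of the
unit circle as $t\to0$.

\begin{lem}\label{lem:conn}
For small $t>0$, each of the four parts $|x|\le1$, $|x|\ge1$, $|y|\le1$ and $|y|\ge1$
of $C$ is connected.
\end{lem}
\begin{proof}
By symmetry, consider one of the first two parts. Its components partition the $M+1$
points above $x=1$. For small complex $t\ne0$, the branch points neither collide nor
meet the unit circle, so the partition varies continuously with~$t$. One turn of $t$
around $0$ fixes the root $Y$ and permutes the other $M$ roots cyclically. Hence the
block of $Y$ is either everything or $\{Y\}$.

In the second case, $Y$ extends to a meromorphic function on $|x|\le1$ or on
$|x|\ge1$. Put $c(x)=[y^M]S$. The function $xc(x)Y(x)$ is integral over $\set C[x]$,
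so it has no finite pole. Its Laurent expansion on the unit circle is then finite on
one side. For $t>0$ this contradicts~\eqref{eq:unb}, because $c$ and $Y$ have
nonnegative coefficients.
\end{proof}

In particular $C$ is connected. Let $\cM_x$ and $\cM_y$ be the fields of functions of
$x$, respectively $y$, that are meromorphic near the closed unit disk. We embed them,
together with $\set C(C)$, in the field of meromorphic germs at a point of $C$ with
$|x|,|y|<1$. By Lemma~\ref{lem:conn}, $K(x,\cdot)$ is irreducible over $\cM_x$. In other
words,
\begin{equation}\label{eq:disj}
 \text{$\cM_x$ and $\set C(C)$ are linearly disjoint over $\set C(x)$,}
\end{equation}
and the same holds for~$y$.

Call the model \emph{flat} if $(dy/dx)^n=f(x)/g(y)$ in $L$ for some $n\ge1$,
$f\in k(x)$ and $g\in k(y)$, where $dy/dx=-K_x/K_y$. To prove flatness, the decoupling
of $F$, or the existence of an invariant, it is enough to prove the corresponding
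statement in $\set C(C)$ for one generic value of~$t$. Indeed, we may take this value
transcendental over the field generated by the weights. There is then an isomorphism
$\set C\to\overline k$ which fixes the weights and sends the value to the variable~$t$.
It shows that $K$ is irreducible over $\overline k$, and it transports the statement to
$\overline k$. We return to $k$ by taking, respectively, the product, the average, or
a nonconstant elementary symmetric function of the Galois conjugates.

The next two lemmas apply to both kinds of models in Theorem~\ref{thm:main}. For small
forward steps, the curve $tS=1$ is irreducible because it is isomorphic to the curve of
the reversed model.

\begin{lem}\label{lem:restr}
Suppose that $Q$ is D-finite in one of its variables, and let $t$ be generic. Then the
restriction of $A$ to the part $0<|x|,|y|<1$ of the curve $tS=1$ is locally a D-finite
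function of~$x$. It is algebraic if $Q$ is algebraic.
\end{lem}
\begin{proof}
Algebraicity, and D-finiteness in a given variable, are preserved when we extract the
coefficient of a power of another variable. On the part of the curve in question we have
$A=F-B$, and $x$ and $y$ are algebraic functions of each other. This gives the claim if
$Q$ is algebraic, or D-finite in $x$ or in~$y$.

Suppose that $Q$ is D-finite in $t$. Substitute $t=1/S(x,y)$ in $A$, on the open set
where $0<|x|,|y|<1$ and $|S(x,y)|>S(1,1)$, and call the result $\Phi(x,y)$. As
$A=\sum_jA_j(t;x)\bar y^j$, with finitely many $A_j$ which are D-finite in $t$, the
function $\Phi$ is D-finite in~$y$. Using $A=F-B$, it is also D-finite in $x$. Hence its
partial derivatives span a finite-dimensional space over $\set C(x,y)$. So $\Phi$
satisfies a linear differential equation for the derivation
$S_y\partial_x-S_x\partial_y$, and this equation restricts to all but finitely many
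level curves of~$S$.
\end{proof}

\begin{lem}\label{lem:irr}
Let $0<t<1/S(1,1)$. No rational differential on the curve $tS=1$ equals $dA$ on
$0<|x|\le1$ and $dF-dB$ on $0<|y|\le1$.
\end{lem}
\begin{proof}
In logarithmic coordinates, the positive real points of the curve form a smooth,
strictly convex oval around the point $x=y=1$. At a point of the oval, the numbers
$td_{ij}x^iy^j$ are the step probabilities of a random walk, and $(A+B)/F$ is the
probability that this walk, started at $(a,b)$, ever leaves $\set N^2$. So $A$ and $B$
converge on the oval. As their coefficients are nonnegative, they are continuous there.
Moreover, $A$ is analytic on the two open arcs between the leftmost and the rightmost
point, and both arcs meet the region $x<1$. The analogous statement holds for~$B$.

If the differential existed, $h=F-A-B$ would thus have derivative zero at all but
finitely many points of the oval, and would be constant. But the drift of the random
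walk is an outer normal of the oval, so it takes every direction. If one of its
coordinates is negative, then $h=0$. If both are positive, then $h>0$, by the strong law
of large numbers and because the walk can first move far from both axes.
\end{proof}

\subsection{Descending}\label{sec:desc}

Throughout this subsection, $C$ is taken at a generic value of~$t$.

\begin{proof}[Proof of {\rm(IV)} for small backward steps]
If $Q$ is algebraic, then $A$ and $B=F-A$ generate the same finite extension of
$\set C(C)$. By~\eqref{eq:disj}, their minimal polynomials over $\set C(C)$ have
coefficients in $\set C(x)$ and $\set C(y)$, respectively. Taking the trace of $F=A+B$
shows that $F$ decouples.
\end{proof}

For differential equations, the same idea leads to flatness.

\begin{lem}\label{lem:desc}
Let $\alpha\in\cM_x$ and $\beta\in\cM_y$ be such that $\alpha\,dx+\beta\,dy$ is the germ
of a rational differential on~$C$. If $\alpha$ is D-finite, then either $\alpha$ and
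$\beta$ are both rational functions, or the model is flat.
\end{lem}
\begin{proof}
Let $r$ be minimal such that $1,\alpha,\alpha',\dots,\alpha^{(r)}$ are linearly dependent
over $\set C(C)$. Put $m=dy/dx$. We have $\alpha\equiv-m\beta$ modulo $\set C(C)$, and
by induction
\[
 -\alpha^{(j)}\equiv m^{j+1}\beta^{(j)}+\binom{j+1}2m^j\frac{dm}{dy}\beta^{(j-1)}+\cdots,
\]
where $\alpha$ is differentiated in $x$ and $\beta$ in~$y$. So the same $r$ is minimal
for $\beta$. If $r=0$, then $\alpha$ and $\beta$ are rational by~\eqref{eq:disj}.
Otherwise there are unique relations
\[
 \alpha^{(r)}+p\,\alpha^{(r-1)}+\cdots\in\set C(C),\qquad
 \beta^{(r)}+q\,\beta^{(r-1)}+\cdots\in\set C(C)
\]
over $\set C(C)$, and \eqref{eq:disj} gives $p\in\set C(x)$ and $q\in\set C(y)$.
Comparing them yields
\[
 \binom{r+1}2\frac{dm}m=q(y)\,dy-p(x)\,dx .
\]
Taking residues, the divisor of $m$ is $x^*D_1-y^*D_2$, where $D_1$ and $D_2$ are
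divisors of degree zero on $\set P^1$ with complex coefficients. Apply a
$\set Q$-linear projection $\set C\to\set Q$ to make the coefficients rational. A
multiple of each $D_i$ is then principal, so $m^n=f(x)/g(y)$ for some $n\ge1$.
\end{proof}

Every model with small steps is flat, whatever its orbit, because $K_y^2\in k(x)$ and
$K_x^2\in k(y)$. With a large step, flatness is a strong condition. To exploit it we
need a fact about curves. Arguments of this type appear in~\cite{HI}; see
also~\cite{Kr} for invariant forms on correspondences.

\begin{lem}\label{lem:jac}
Let $\pi_i\colon Z\to Z_i$, for $1\le i\le d$, be nonconstant maps of irreducible curves
over an algebraically closed field of characteristic zero. If a nonzero rational
differential $\eta$ on $Z$ is a pullback from every $Z_i$, then so is some nonconstant
rational function.
\end{lem}
\begin{proof}
Every rational differential on a curve is the pullback of an invariant differential
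under a rational map to a commutative algebraic group, namely a generalized Jacobian
\cite[Ch.~V]{Se}. So there are rational maps $j_i\colon Z\to G_i$ that factor through
$\pi_i$, and invariant forms $\theta_i$ on $G_i$ with $j_i^*\theta_i=\eta$. After
translations, the image of $j=(j_1,\dots,j_d)$ contains~$0$. Let $G\subset\prod G_i$ be
the connected algebraic group it generates. The sum map $Z^n\to G$ is dominant for large
$n$, so an invariant form on $G$ is determined by its pullback to~$Z$. Thus all
$\theta_i$ induce the same nonzero form on~$G$.

This form vanishes on each kernel $N_i$ of $G\to G_i$, hence on $N=N_1+\dots+N_d$. So
$N\ne G$, and $Z\to G/N$ is nonconstant. This map factors through each
$G/N_i\subset G_i$, hence through each~$\pi_i$. It remains to pull back a suitable
function from $G/N$.
\end{proof}

\begin{lem}\label{lem:flat}
A flat model with a large forward step has a finite orbit.
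\end{lem}
\begin{proof}
By symmetry we may assume $M\ge2$. We work in $\overline L$. Let $\Gamma$ be the Galois
group of $K(x,\cdot)$ over $k(x)$. It is transitive, and the roots other than $Y$ are
conjugate over $\set C(x)((t))$, which contains~$Y$. So $\Gamma$ is doubly transitive of
degree at least three. In particular its center is trivial, and its nontrivial normal
subgroups are transitive.

Write $f(x)\,dx^n=g(y)\,dy^n$, and put $L_x=\overline k(x,f(x)^{1/n})$. This is a Galois
extension of $k(x)$, so the Galois group of $K(x,\cdot)$ over $L_x$ is normal in
$\Gamma$. If it were trivial, $\Gamma$ would be a quotient of $\Gal(L_x/k(x))$. The
subgroup $\Gal(L_x/\overline k(x))$ is central, because $k$ contains the roots of unity.
Its image in $\Gamma$ would be transitive, because $K$ is irreducible over
$\overline k$. This is impossible. Hence $K(x,\cdot)$ is irreducible over~$L_x$.

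Let $x_1,\dots,x_d$ be the roots of $K(\cdot,y)$. They are conjugate to $x$ over $k(y)$.
So $K(x_i,\cdot)$ is irreducible over $L_{x_i}$, and $g(y)^{1/n}dy$ is a differential of
every field~$L_{x_i}$. By Lemma~\ref{lem:jac}, these fields have a common element
$z\notin\overline k$. Let $\Sigma$ be the finite set of conjugates of $y$ over
$\overline k(z)$. It contains all roots of all $K(x_i,\cdot)$. Applying automorphisms of
$\overline L$ over $\overline k(z)$, we find that $K(x',y')=K(x',y'')=0$ and
$y'\in\Sigma$ imply $y''\in\Sigma$. So the second coordinate of every pair in the orbit
lies in $\Sigma$, and the orbit is finite.
\end{proof}

\begin{proof}[Proof of {\rm(III)} when there is a large forward step]
By Lemma~\ref{lem:restr}, $A$ is D-finite, and $A'\,dx+B'\,dy=dF$. By
Lemma~\ref{lem:irr}, $A'$ and $B'$ are not both rational. Now apply
Lemmas~\ref{lem:desc} and~\ref{lem:flat}.
\end{proof}

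\subsection{Consequences}

Consider the unweighted step sets
\[
 \mathcal H_n=\{(-1,0),\ (-1,-1),\ (n,0),\ (n,1)\},\qquad n\ge1,
\]
of which $\mathcal H_1$ is Gessel's. Bonnet and Hardouin conjectured that their orbits
are finite and that the starting points listed below decouple. They proved algebraicity
for several of these points when $n\le4$ \cite{BH2,BH}. The case $n=1$ of the following
result contains Theorem~\ref{thm:gessel}.

\begin{cor}\label{cor:H}
For every $n\ge1$ and every starting point, the generating function of $\mathcal H_n$ is
D-finite. It is algebraic for the starting points $(n-1,0)$ and $((n+1)q-1,q-1)$ with
$q\ge1$. If $n\ge2$, it is transcendental for all other starting points.
\end{cor}
\begin{proof}
The two roots of $K(x,\cdot)$ in $L$ are $y$ and $\tilde y=1/(x^{n+1}y)$, and
$S=x^n(1+y)(1+\tilde y)$. With $\varphi(y)=(1+y)^{n+1}/y^n$ we get
\begin{equation}\label{eq:H}
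 \varphi(y)\varphi(\tilde y)=S^{n+1},\qquad x=(1+1/y)(1+1/\tilde y)/S .
\end{equation}
Symmetric functions of $y$ and $\tilde y$ lie in $k(x)$. Hence
$\varphi(y)+\varphi(\tilde y)=\varphi(y)+S^{n+1}/\varphi(y)$ is an invariant, and
\[
 x^ny=-\bar x+\frac{Sy}{1+y},\qquad (x^{n+1}y)^q=(y^{-q}+\tilde y^{-q})-y^{-q}
\]
are decouplings. The first two claims follow from (I) and~(II).

For the last claim we use (IV). Let $n\ge2$, and suppose $x^py^q=f(x)+g(y)$ with
$p,q\ge1$. Put $\beta(y)=(1+1/y)^p$ and $\alpha(y)=y^q\beta(y)$. Subtracting the same
identity for $\tilde y$ gives
\[
 \alpha(y)\beta(\tilde y)-\beta(y)\alpha(\tilde y)=S^p\bigl(g(y)-g(\tilde y)\bigr).
\]
Here we may replace $y$ and $\tilde y$ independently by any $y_1$ and $\tilde y_1$ with
$\varphi(y_1)=\varphi(y)$ and $\varphi(\tilde y_1)=\varphi(\tilde y)$. Indeed, if $x_1$
is defined from $y_1,\tilde y_1$ by the second formula in~\eqref{eq:H}, then
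$x_1^{n+1}y_1\tilde y_1=1$ and $S(x_1,y_1)=S$. Eliminating $g$, we obtain
\[
 \bigl(\alpha(y)-\alpha(y_1)\bigr)\bigl(\beta(\tilde y)-\beta(\tilde y_1)\bigr)
 =\bigl(\beta(y)-\beta(y_1)\bigr)\bigl(\alpha(\tilde y)-\alpha(\tilde y_1)\bigr).
\]
Now $\beta\notin\set C(\varphi)$, since $\varphi(0)=\varphi(\infty)$ but
$\beta(0)\ne\beta(\infty)$. As $y$ and $\tilde y$ are algebraically independent over
$\set C$, there is thus a $\lambda\in\set C$ with
$\alpha(y)-\alpha(y_1)=\lambda(\beta(y)-\beta(y_1))$ for all~$y_1$. That is,
$(1+1/y)^p(y^q-\lambda)\in\set C(\varphi)$. This function has a pole of order $q$ at
infinity, hence one of order $nq$ at zero. If $\lambda=0$, this means $p=(n+1)q$.

If $\lambda\ne0$, it means $p=nq$, and we must show that $q=1$. Otherwise $y^q-\lambda$
has a root $y_0\ne-1$. All $n+1$ roots of $(1+y)^{n+1}-\varphi(y_0)y^n$ then satisfy
$y^q=\lambda$. Their product is $\pm1$, so they have modulus one. Their reciprocals add
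up to $-(n+1)$, so they all equal $-1$, a contradiction.
\end{proof}

\section{Walks with small forward steps}\label{sec:fwd}

We now take a nondegenerate model with small forward steps, and prove the remaining cases
of (III) and~(IV). The difficulty is that $A$ and $B$ may depend on both $x$ and $y$, so
that Lemma~\ref{lem:desc} does not apply to them. We will construct from them a pair of
functions to which it does.

Write the step polynomial as $S(\bar x,\bar y)$. Then $S$ has small backward steps, and
the orbits of the two models are both finite or both infinite. The symbols
$K,M,C,\rho,u,v,R$ refer to $S$, and $t$ is generic. Let $F^\circ,A^\circ,B^\circ$ be the
terms on the right of~\eqref{eq:K} for the \emph{given} model, evaluated at
$(\bar x,\bar y)$. Then $A^\circ$ is a polynomial in $y$ of degree at most $\deg_yK-2$,
whose coefficients are meromorphic for $|x|>1/4$, infinity included. The analogous
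statement holds for $B^\circ$. On the part $|x|,|y|>1/4$ of $C$ we have
$A^\circ+B^\circ=F^\circ$.

Put $\omega=dx/K_y=-dy/K_x$, and define a meromorphic differential by
\[
 \Theta=A^\circ\omega\quad\text{on }|x|>1/4,\qquad
 \Theta=(F^\circ-B^\circ)\,\omega\quad\text{on }|y|>1/4 .
\]
Write $\Tr_x$ and $\Tr_y$ for summation over the fibers of $x$ and $y$. Lagrange
interpolation gives $\Tr_x(y^j\omega)=0$ for $0\le j\le\deg_yK-2$, and similarly for
$\Tr_y$. Hence
\begin{equation}\label{eq:tr}
 \Tr_x\Theta=0,\qquad\Tr_y(\Theta-F^\circ\omega)=0
\end{equation}
for $|x|>1/4$ and for $|y|>1/4$, respectively.

\subsection{Continuing}

We continue $\Theta$ into the missing part of $C$ from both of its ends, and compare the
results. By Lemma~\ref{lem:nf}, we have $|R(u,v)|\le\kappa\max(|u|,|v|)^2$ for
$|u|,|v|\le16/|\rho|$, with $\kappa$ independent of~$t$. Assume $64\kappa t\le1/100$. By
Rouch\'e's theorem, for $1/2\le|u|\le2/|\rho|$ there is exactly one point of $C$ above $u$
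with $|v|<8|u|$. We denote it by $v=V(u)$ and speak of the \emph{sheet}~$V$. It satisfies
\begin{equation}\label{eq:V}
 |V(u)-1/u|\le|u|/100 .
\end{equation}
The sheet $u=U(v)$ is defined symmetrically. Note that $|y|<1$ on the sheet $V$ and
$|x|<1$ on the sheet~$U$.

\begin{lem}\label{lem:jump}
There are nonzero $\psi\in\cM_x$ and $\chi\in\cM_y$, and a meromorphic differential
$\Theta^-$ on the part $|x|\le1$ of $C$, with the following properties.
\begin{enumerate}
\item[(i)] $\psi(x)\,dx=\chi(y)\,dy$ on the sheet $V$ where $|u|\ge1$ and $|x|\le1$, and on
the sheet $U$ where $|v|\ge1$ and $|y|\le1$.
\item[(ii)] Near $|x|=1$, we have $\Theta^-=\Theta+\psi(x)\,dx$ on the sheet $V$, and
$\Theta^-=\Theta$ on the other $M$ sheets.
\end{enumerate}
\end{lem}
\begin{proof}
Suppose that $\Theta$ is defined where $\max(|u|,|v|)>r$, and that the identities
\eqref{eq:tr} hold for $|u|>r$ and $|v|>r$, respectively. This is the case for
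$r=1/(2|\rho|)$. The differentials
\[
 \Theta_1=-\sum_{v\ne V(u)}\Theta(u,v),\qquad
 \Theta_2=F^\circ\omega-\sum_{u\ne U(v)}(\Theta-F^\circ\omega)(u,v),
\]
where the sums run over the other points of a fiber, are regarded as living on the sheets
$V$ and~$U$. Since the points in the first sum have $|v|\ge8|u|$, the differential
$\Theta_1$ is meromorphic for $\max(r/8,1/2)<|u|<2/|\rho|$. It equals $\Theta$ for
$|u|>r$. The same holds for $\Theta_2$, with $v$ in place of~$u$. A point with
$2<\max(|u|,|v|)\le r$ either lies on $V$ and has $|v|<|u|$, or lies on $U$ and has
$|u|<|v|$. So $\Theta_1$ and $\Theta_2$ extend $\Theta$, and our supposition holds with
$\max(r/2,2)$ in place of~$r$. After finitely many rounds we reach $r=2$. Then $\Theta_1$
is defined for $|u|>1/2$, and $\Theta_2$ for $|v|>1/2$.

A point with $|u|<3/2$ and $|v|<3$ has $|uv-1|<1/4$, so it lies on the sheet $U$, with
$|v|>1/2$. We can therefore define $\Theta^-$ on the part $|u|<3/2$ of $C$ to be $\Theta$
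where $|v|>2$, and $\Theta_2$ where $|v|<3$. Put $\psi(x)\,dx=\Tr_x\Theta^-$. This is
meromorphic for $|u|<3/2$. Near the closed curve $v=V(u)$, $|u|=1$, where the two sheets
coincide, it equals $\Theta_2-\Theta_1$. The symmetric argument, applied to
$\Theta-F^\circ\omega$, shows that $\Theta_2-\Theta_1=\chi(y)\,dy$ with $\chi$ meromorphic
for $|v|<3/2$.

Suppose that $\chi$ is meromorphic for $|v|<r$, where $r\ge3/2$. By~\eqref{eq:V}, we have
$|V(u)|<r$ for $1\le|u|<\min(2r,2/|\rho|)$. So the identity $\psi\,dx=\chi\,dy$ on the
sheet $V$ continues $\psi$ to this range. Alternating between the two variables, we
continue $\psi$ to $|u|<2/|\rho|$ and $\chi$ to $|v|<2/|\rho|$. These disks contain the
closed unit disks in $x$ and $y$, which proves~(i). For $|u|\ge1$ we continue $\Theta^-$
by $\Theta_1+\psi\,dx$ on the sheet $V$, and by $\Theta$ on the other sheets. This
gives~(ii).

If $\psi$ were zero, $\Theta^-$ and $\Theta$ would glue to a rational differential on $C$
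which agrees with $\Theta$ on $|x|\ge1$ and on $|y|\ge1$. Then $d(\Theta/\omega)$ would
contradict Lemma~\ref{lem:irr} for the given model.
\end{proof}

\subsection{Concluding}

Let $\theta_0,\theta_1,\dots,\theta_M$ be the germs at $x=1$ of $\Theta/dx$ on the $M+1$
sheets, with $\theta_0$ on the sheet~$V$. Put $\theta_0^-=\theta_0+\psi$. By
Lemmas~\ref{lem:conn} and~\ref{lem:jump} and by~\eqref{eq:tr}:
\begin{itemize}
\item loops in $|x|\ge1$ permute $\theta_0,\theta_1,\dots,\theta_M$ transitively, and the
sum of these germs is~$0$;
\item loops in $|x|\le1$ permute $\theta_0^-,\theta_1,\dots,\theta_M$ transitively, and
the sum of these germs is~$\psi$.
\end{itemize}
In particular, all these germs are analytic continuations of the germ of $A^\circ/K_y$ at
a point with $|x|,|y|>1$. Lemma~\ref{lem:restr} applies to that germ.

\begin{proof}[End of the proof of {\rm(IV)}]
Suppose that $Q$ is algebraic. Then our germs are branches of one algebraic function. Its
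monodromy group is finite, so the $\set C$-span of its branches carries an invariant
positive definite Hermitian form. Transitivity gives
$\|\theta_0\|=\|\theta_1\|=\|\theta_0^-\|$. The $M+1$ germs of the second family have the
same inner product with their sum, so $\langle\theta_0^-,\psi\rangle=\|\psi\|^2/(M+1)$.
Therefore
\[
 0=\|\theta_0^--\psi\|^2-\|\theta_0^-\|^2=\Bigl(1-\frac2{M+1}\Bigr)\|\psi\|^2 .
\]
As $\psi\ne0$, we get $M=1$. The same argument applies with $x$ and $y$ exchanged. So the
given model has small backward steps, and $F$ decouples by \S\ref{sec:desc}.
\end{proof}

\begin{proof}[End of the proof of {\rm(III)}]
Suppose that $Q$ is D-finite in one variable. Then $\psi=\theta_0^--\theta_0$ is D-finite.
Apply Lemma~\ref{lem:desc} to $\psi$ and $-\chi$. If both are rational, then
$dy/dx=\psi/\chi$, so $S$ is flat in either case. If there is a large step, the orbit is
finite by Lemma~\ref{lem:flat}.

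There remains the case of small steps. It is treated in~\cite{DEPR} by other means; we
include a proof that covers every starting point. Suppose that the orbit is infinite. The
map $x$ is a double cover, which is trivial over the unit circle and connected over both
disks. So it has at least four branch points. As $K_y^2$ is a polynomial in $x$ of degree
at most four on $C$, the curve has genus one and $\omega$ has neither zeros nor poles. Put
\[
 \partial=K_y\frac d{dx}=-K_x\frac d{dy},\qquad h=\psi K_y=-\chi K_x\ne0,
\]
and let $\partial^rh+c_1\partial^{r-1}h+\dots+c_rh=0$ be the equation of least order for
$h$ over $\set C(C)$. By~\eqref{eq:disj}, the involution of $\set C(C)$ over $\set C(x)$
extends to $\cM_x(y)$ over $\cM_x$. It changes the signs of $h$ and of~$\partial$, so it
sends $c_j$ to $\pm c_j$. Thus $c_j^2\in\set C(x)$, and likewise $c_j^2\in\set C(y)$. As
there is no invariant, the $c_j$ are constant.

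In the local coordinate $\int\omega$, every continuation of $h$ is then an exponential
polynomial and has no pole. So $h^2=H_1(x)=H_2(y)$, where $H_1$ and $H_2$ are holomorphic
on the closed unit disk. By Lemma~\ref{lem:jump}(i), each boundary value of either
function is an interior value of the other. By the maximum principle, $h$ is constant.
Since the involution changes its sign, $h=0$, a contradiction.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\subsection{Consequences}

The 13\,110 models of~\cite{BBM} have small forward steps and at least one large backward
step. They are nondegenerate, since trivial models and half-plane models are omitted from
the list. Of the 240 with a finite orbit, nine were left conjecturally D-finite. Of the
12\,870 with an infinite orbit, sixteen were left conjecturally not D-finite.
Theorem~\ref{thm:main} confirms both conjectures.

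\begin{cor}\label{cor:BBM}
Among these 13\,110 models, exactly the 240 with a finite orbit have a D-finite complete
generating function $Q(t;x,y)$. None has an algebraic one.
\end{cor}

Specializations of $Q$ can be simpler than $Q$ itself. For two of the nine models,
$Q(t;0,0)$ is algebraic~\cite{BH}.

\section{A Counterexample: large steps of both kinds}\label{sec:counter}

For the model of Theorem~\ref{thm:counter} we have
$S=x^2+xy+y^2+\bar x^2\bar y+\bar x\bar y^2$. With $I(x)=x^3-\bar x^2-x/t$,
\[
 I(x)-I(y)=(x-y)(S-1/t).
\]
So $I$ is an invariant and the orbit is finite. Fix a small $t>0$, and put
\[
 G(x,y)=x^2y^2(1-tS)Q,\qquad D(x)=G(x,x)=(x^4-3tx^6-2tx)\,Q(t;x,x).
\]
These series converge for $|x|,|y|\le2$. If $Q$ were D-finite, then $D$ would be D-finite
for all but finitely many~$t$. We assume that $D$ is D-finite, and derive a contradiction
in two steps: $D$ must be rational, and it cannot be rational.

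By~\eqref{eq:K}, $G-x^2y^2$ is the sum of a function affine in $x$ and a function affine
in~$y$. Let $x_1,x_2,x_3$ be distinct roots of $I(x)=z$ in $|x|<2$, so that $G(x_i,x_j)=0$
for $i\ne j$. The second divided difference of $G$ in both variables at these points gives
\begin{equation}\label{eq:D}
 \sum_{i=1}^3\frac{D(x_i)}{\prod_{j\ne i}(x_i-x_j)^2}=1 .
\end{equation}

\subsection{Continuing}

The equation $I(x)=z$ reads $tx^5-x^3-tzx^2-t=0$. By Rouch\'e's theorem, it has three
roots in $|x|<2$ if $|tz|\le1$, and two roots in $|x|<1/2$ if $|tz|\ge1$. Choose a base
point with $|tz|=1$, and number the roots so that $|x_1|,|x_2|<1/2$ and $|x_3|<2$. Put
$N=\set C(x_1,\dots,x_5)$, and $D_i=D(x_i)$ for $i\le3$. As $D$ is D-finite, continuation
along loops that avoid a finite set acts by automorphisms on the field generated by all
branches of the $x_i$ and~$D_i$.

The function $I$ has five critical points in $\set C^*$, all simple. Three have
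$x^3\sim2t$, with distinct critical values $z\sim-3x/(2t)$ in $|tz|<1$. Two have
$x^2\sim1/(3t)$, with distinct critical values $z\sim-2x/(3t)$ in $|tz|>1$. This has two
consequences.
\begin{itemize}
\item Loops in $|tz|\le1$ fix $x_4$ and $x_5$, induce every permutation of $x_1,x_2,x_3$,
and permute $D_1,D_2,D_3$ accordingly. Indeed, the group is generated by transpositions.
It is transitive, because a double cover of a disk with three branch points has genus one
and cannot lie in the $x$-plane.
\item Each transposition of $x_3,x_4,x_5$ is induced by a loop in $|tz|\ge1$ that fixes
$x_1,x_2,D_1,D_2$. Indeed, a finite critical value gives one such loop, and we may
conjugate it by a loop around infinity, which permutes $x_3,x_4,x_5$ cyclically.
\end{itemize}

Let $\alpha$ and $\beta$ be loops of these two kinds which induce $(2\,3)$ and $(3\,4)$. Put
\[
 r_i=\frac1{x_i-x_1},\qquad e_{ij}=(x_i-x_j)^2-D_1(r_i-r_j)^2,\qquad
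 \ell=2r_2^2D_2-e_{23}-e_{24}+e_{34}.
\]
Equation~\eqref{eq:D} becomes $r_2^2D_2+r_3^2D_3=e_{23}$, so $\alpha\ell=-\ell$. Also
$\beta\ell=\ell$. Hence $\sigma_1=(\alpha\beta)^3$ fixes $D_1$ and every element of $N$,
and sends $\ell$ to~$-\ell$. Modulo the additive group $N$ we have
$\ell/(2r_2^2)\equiv D_2+pD_1$, and therefore
\[
 \sigma_1D_2\equiv-D_2-2pD_1,\qquad p=\frac{(x_3-x_2)(x_4-x_2)}{(x_3-x_1)(x_4-x_1)}.
\]
In the same way, $(1\,3)$ and $(3\,5)$ give a loop $\sigma_2$ which fixes $D_2$ and every
element of $N$, with
\[
 \sigma_2D_1\equiv-D_1-2qD_2,\qquad q=\frac{(x_3-x_1)(x_5-x_1)}{(x_3-x_2)(x_5-x_2)}.
\]

\subsection{Concluding}

The loop $\sigma=\sigma_1\sigma_2$ acts on $\mathbf D=(D_1,D_2)$ by an affine map over $N$,
whose linear part $T$ has determinant $1$ and trace $4pq-2$. The cross-ratio
\[
 pq=\frac{(x_4-x_2)(x_5-x_1)}{(x_4-x_1)(x_5-x_2)}
\]
is different from $1$, but tends to $1$ as $z\to\infty$. So the trace is not constant, and
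$T$ has no eigenvalue in~$\set C$. In particular the affine map has a fixed point
$\mathbf D_0\in N^2$, and $\sigma^n(\mathbf D-\mathbf D_0)=T^n(\mathbf D-\mathbf D_0)$. The
branches of a D-finite function span a finite-dimensional space over $\set C$. Hence
$P(T)(\mathbf D-\mathbf D_0)=0$ for some nonzero polynomial $P$ over~$\set C$. As $P(T)$ is
invertible, $\mathbf D=\mathbf D_0$. Thus $D_1$ lies in $N$ and is fixed by $(2\,3)$,
$(3\,4)$ and $(3\,5)$. It follows that $D_1\in\set C(x_1)$, so $D$ is rational.

Since $\Gal(N/\set C(z))$ is the full symmetric group, \eqref{eq:D} now holds for any three
of the five roots. Let $z\to\infty$. Then $|x_1|$, $|x_2|$ and $|x_1-x_2|$ are of order
$|z|^{-1/2}$, while $x_3,x_4,x_5$ are asymptotic to the three cube roots of~$z$. For the
triple $x_1,x_2,x_3$, the first two terms of~\eqref{eq:D} are $O(|z|^{-1/6})$, because
$D(0)=0$. Hence $D(x)\sim x^4$ at infinity. For the triple $x_3,x_4,x_5$, each term
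of~\eqref{eq:D} then tends to $1/9$, and their sum tends to $1/3$ instead of~$1$. This
contradiction proves Theorem~\ref{thm:counter}.

\end{document}
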